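\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\varphi}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\begin{document}

\title[Junctions in Piecewise Analytic Billiards]{Junctions in Piecewise Analytic Convex Billiards: An Obstruction to Zero Entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study strictly convex billiard tables of class $C^2$ whose boundary is assembled from finitely many analytic arcs. A point where the boundary fails to be analytic is called a junction.

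We prove that a single junction, however smooth, forces positive topological entropy. More precisely, it destroys every invariant curve of small rational rotation number. Hence a table of this class with zero entropy is analytic, and a piecewise conic one is an ellipse. The classical criteria of Mather and Hubacher require a zero or a jump of the curvature.

No genericity or closeness assumption is made. The proof extends the return map along a resonant invariant curve to the complex domain, where the junctions prevent stable and unstable manifolds from coinciding.
\end{abstract}

\section{Introduction}

Billiards in convex plane domains have been a testing ground for conservative dynamics since the work of Birkhoff. The billiard in an ellipse is integrable, and the Birkhoff conjecture asserts that no other smooth strictly convex table is. A stronger question asks whether every other table is chaotic, in the sense of having positive topological entropy.

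Much is now known about integrability. The conjecture was proved near ellipses in \cite{ADK,KS}, for centrally symmetric tables in \cite{BM}, and for polynomial integrals in \cite{G}. Recently, in the preprints \cite{O1,O2}, it is shown that a $C^\infty$ table of positive curvature is an ellipse if a neighborhood of the boundary is foliated by invariant curves. These theorems do not yield entropy, because a resonance may open into a chain of islands whose separatrices still coincide.

Most results on entropy are perturbative or generic. In \cite{DR}, separatrices are split for entire perturbations of ellipses. Positive entropy is generic among smooth tables \cite{Ch,XZ}, and in \cite{BFLS} it is shown to be open and dense among analytic ones.

For an individual table there are two classical criteria. Mather \cite{M} proved that a zero of the curvature destroys all invariant curves. Hubacher \cite{H} proved that a jump of the curvature destroys those near the boundary. In both cases a theorem of Angenent \cite{A} gives positive entropy. In \cite{CR}, curvature jumps are used to build symbolic dynamics for tables made of circular arcs.

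These arguments stop when the curvature is continuous and positive. If the arcs fit together smoothly enough, invariant curves do accumulate on the boundary, by Lazutkin's theorem \cite{L}. The authors of \cite{CR} point out that they cannot treat $C^2$ tables made of elliptic arcs. The best known one is the hexagonal string table, which Fetter \cite{Fe} proposed as a possibly integrable example. Numerical evidence against this is given in \cite{BY}. For string tables over polygons, the preprint \cite{BS} announces, by an argument specific to elliptic arcs, that there are no caustics near the boundary. We do not use that statement.

The purpose of this paper is to answer the entropy question for all strictly convex $C^2$ tables that are piecewise analytic but not analytic. We prove that every such table has positive entropy, whatever its arcs are and whichever derivative of the curvature jumps. In the case of positive curvature we prove more: no sufficiently small rational number is the rotation number of an invariant curve. Tables with analytic boundary are not covered.

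Our method is to complexify the orbits on a hypothetical resonant invariant curve. At a suitable complex distance, a junction gives a kick which grows superlinearly, so the return map traps bounded orbits as a H\'enon-like map does (see \cite{Du}). A connection between periodic orbits would then carry a bounded nonconstant entire function. The idea of excluding connections in this way is due to Ushiki \cite{U}, for automorphisms of $\C^2$. Here the maps are only locally defined, they depend on the itinerary of the orbit, and the periodic orbits may be degenerate.

Section \ref{basic} recalls the facts we need on convex billiards. In Section \ref{setting} we define junctions, describe the complex extension of the dynamics and state the results. The main theorem is proved in Section \ref{proof}. Two models are presented in Section \ref{models}, and some open questions in Section \ref{further}. Two technical lemmas are proved in the appendices.

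\section{Basic Concepts}\label{basic}

Let $\Omega\subset\R^2$ be a bounded strictly convex domain whose boundary is of class $C^2$ and is oriented counterclockwise. Denote its length by $L$, its arc length by $s$ and its curvature by $\kappa$. A state of the billiard is a pair $(s,\p)$, where $\p$ is the angle from the positive tangent to the outgoing ray. The \textbf{billiard map} $T(s,\p)=(s',\p')$ is a twist homeomorphism of the annulus $(\R/L\Z)\times[0,\pi]$. It preserves $\sin\p\,ds\wedge d\p$, and its boundary rotation numbers are $0$ and $1$.

An \textbf{invariant curve} is a homotopically nontrivial $T$-invariant Jordan curve in the open annulus. By Birkhoff's theorem (see \cite{M}), it is a graph over $s$. The map $T$ acts on it as an orientation preserving circle homeomorphism, so it has a \textbf{rotation number}. The lines tangent to a convex caustic form such a curve.

We use the following two results.

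\begin{theorem}[Angenent \cite{A}]\label{angenent}
Consider an area-preserving twist homeomorphism of the closed annulus. Suppose that some number strictly between its boundary rotation numbers is not the rotation number of a homotopically nontrivial invariant circle. Then some iterate has a compact invariant set with a Bernoulli shift as a factor. In particular, the topological entropy is positive.
\end{theorem}

\begin{theorem}[Mather \cite{M}]\label{mather}
If $\kappa$ vanishes at some point, then $T$ has no invariant curve.
\end{theorem}

When $\kappa>0$, we work in the \textbf{Lazutkin coordinates} \cite{L}
$$x=\frac1K\int_0^s\kappa^{2/3}\,ds,\qquad y=\frac{2}{K}\,\kappa^{-1/3}\p,\qquad K=\int_0^L\kappa^{2/3}\,ds.$$
We take $x\in\R$, so that one turn is $x\mapsto x+1$, and we write $T(x,y)=(x',y')$. On an analytic arc the billiard map is analytic up to $\p=0$. With $\rho=1/\kappa$, it is given by $s'=s+2\rho\p+O(\p^2)$ and $\p'=\p-\frac23\frac{d\rho}{ds}\p^2+O(\p^3)$. Therefore
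\begin{equation}\label{regular}
x'=x+y+O(y^2),\qquad y'=y+O(y^3).
\end{equation}
If $\kappa$ is only Lipschitz, then $\kappa$ varies by $O(\p)$ along one step, and we still have
\begin{equation}\label{lipschitz}
x'=x+y+O(y^2),\qquad y'=y+O(y^2).
\end{equation}

\section{Setting the Problem and Main Result}\label{setting}

\subsection{Junctions}

\begin{definition}
The curve $\partial\Omega$ is \textbf{piecewise analytic} if it is a finite union of closed arcs, each of which extends to a regular analytic arc past both of its ends. A \textbf{junction} is a point at which $\partial\Omega$ is not analytic.
\end{definition}

At a junction, take Cartesian coordinates $(X,Y)$ along the tangent and the inner normal. The arcs before and after the junction are graphs of distinct analytic germs $F_-$ and $F_+$. Since $\partial\Omega$ is $C^2$, the difference $F_+-F_-$ vanishes at $0$ to a finite order $r\geq3$, which we call the \textbf{order} of the junction. Equivalently, the first derivative of $\kappa$ that jumps is the $(r-2)$-th.

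We consider the following \textbf{(J) conditions}:
\begin{enumerate}
\item[$(J_1)$] $\partial\Omega$ is of class $C^2$, piecewise analytic, and has positive curvature;
\item[$(J_2)$] $\partial\Omega$ has at least one junction.
\end{enumerate}

Under these conditions, let $m$ be the number of junctions and let $k\geq 3$ be their least order. Denote their lifted Lazutkin coordinates by $\ell_i$, $i\in\Z$, in increasing order, and put $I_i=[\ell_i,\ell_{i+1}]$. Throughout, $c$, $C$ and the constants in $O(\cdot)$ depend only on $\Omega$, unless we say otherwise.

\begin{lemma}\label{real}
Assume $(J)$. On an invariant curve of small rotation number $\om>0$, we have $y=\om+O(\om^2)$.
\end{lemma}

\begin{proof}
Let $(x_j,y_j)$ be an orbit on the curve, and let $n$ be the first time with $x_n\geq x_0+1$. Since the induced circle map is monotone, $(n-1)\om\leq1\leq n\om$. Thus one of the first $n-1$ steps has length at most $2\om$. As $x'-x\geq cy$ on the whole annulus, $y=O(\om)$ at that step.

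From there we apply \eqref{regular} forward and backward, except at the boundedly many steps which cross a junction, where we apply \eqref{lipschitz}. This gives $y_j=y_0+O(\om^2)$ for $0\leq j\leq n$. Hence $1+O(\om)=x_n-x_0=ny_0+O(\om)$, and the claim follows.
\end{proof}

\subsection{Complex Extension of the Dynamics}

There are two kinds of short steps. A \textbf{regular step} $f_{i,i}$ begins and ends on $I_i$. It extends holomorphically to a fixed complex neighborhood of $I_i\times\{0\}$, where \eqref{regular} still holds. A \textbf{crossing step} $f_{i-1,i}$ begins on $I_{i-1}$ and ends on $I_i$. To complexify it, we continue the coordinates of the initial state from $I_{i-1}$, and those of the final state from $I_i$.

The relevant complex scale is
$$\la=\om^{2/(k-1)}.$$
Notice that $\om\leq\la$, that $\la^{k-1}=\om^2$, and that $\la\to0$ as $\om\to0$.

\begin{lemma}[Extension]\label{extension}
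Assume $(J)$, and let $\ell$ be a junction of order $r$. There are $c,C>0$ with the following property. For every $R\geq2$ and all $\om>0$ small enough, depending on $R$, the crossing step at $\ell$ extends to an injective holomorphic map on
$$D=\{(x,y)\in\C^2;\ |x-\ell|<2R\la,\ |y-\om|<R\om\la\}.$$
On $D$ we have $|x'-x-y|\leq\om$, and:
\begin{enumerate}[i)]
\item if $r>k$, then $|y'-y|\leq\om\la$;
\item if $r=k$, then $|y'-y|\geq\om\la\left(cu^k-C(1+u)^{k-1}\right)$, where $u=|x'-\ell|/\la$.
\end{enumerate}
\end{lemma}

Lemma \ref{extension} is proved in Appendix \ref{appA}. It is important that $c$ and $C$ do not depend on $R$.

We also need complex invariant manifolds at periodic points that may fail to be hyperbolic. Let $G(x,y)=(x',y')$ be a real-analytic germ fixing $0\in\R^2$. We call a real forward orbit $(x_n,y_n)$ of $G$ \textbf{descending} if it converges to $0$ and $x_n$ is strictly decreasing.

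\begin{lemma}[Stable curve]\label{stable}
Suppose that $G$ preserves a real-analytic area form, that $0$ is an isolated fixed point, that $\tr DG(0)\geq2$ and $\partial x'/\partial y\,(0)\neq0$, and that a descending orbit exists. Then every neighborhood of $0$ in $\C^2$ contains a holomorphically embedded disc $V$ such that:
\begin{enumerate}[i)]
\item $G(V)\subset V$;
\item every descending orbit eventually lies in $V$, and the Poincar\'e distance in $V$ between its consecutive points tends to zero.
\end{enumerate}
\end{lemma}

Stable curves at degenerate fixed points of this type were studied by Fontich \cite{Fo}. We prove the form that we need in Appendix \ref{appB}.

\subsection{Main Result}

\begin{mtheorem}\label{thmA}
Let $\Omega$ satisfy the $(J)$ conditions. There exists $\om_0>0$ such that no invariant curve of the billiard map has a rational rotation number in $(0,\om_0)$.
\end{mtheorem}

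Theorem \ref{thmA} is proved in Section \ref{proof}. It excludes curves of periodic points as well as curves made of periodic points and connections between them. The second case is what gives chaos.

\begin{mtheorem}\label{thmB}
Let $\Omega$ be strictly convex, with piecewise analytic boundary of class $C^2$.
\begin{enumerate}
\item If $\partial\Omega$ is not analytic, then the billiard map has positive topological entropy, and some iterate has a compact invariant set with a Bernoulli shift as a factor.
\item If $\partial\Omega$ consists of arcs of conics and the entropy is zero, then $\Omega$ is an ellipse.
\end{enumerate}
\end{mtheorem}

\begin{proof}
If $\kappa$ vanishes somewhere, apply Theorem \ref{mather}. Otherwise, apply Theorem \ref{thmA}. In both cases some rotation number is missing, so Theorem \ref{angenent} gives (1). In (2) the boundary is analytic by (1), and an analytic closed curve containing an arc of a conic lies in that conic.
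\end{proof}

\begin{remark}
If a neighborhood of $\{\p=0\}$ is foliated by invariant curves, then their rotation numbers take all small positive values. By Theorem \ref{thmA}, a table satisfying $(J_1)$ with this property is analytic. So the rigidity theorem of \cite{O2}, stated for $C^\infty$ tables, extends to all tables satisfying $(J_1)$.
\end{remark}

\section{Proof of Theorem \ref{thmA}}\label{proof}

Suppose that $\Gamma$ is an invariant curve with rotation number $\om=p/q$, where $\om$ is small. Write $\tau(x,y)=(x+p,y)$.

Let $z^0_j=(x^0_j,y^0_j)$, $j\in\Z$, be a lifted orbit on $\Gamma$, which we call the \textbf{reference orbit}. An \textbf{itinerary} for it is a sequence $(i_j)$ with $x_j^0\in I_{i_j}$. If $x_j^0$ is a junction, either adjacent arc may be chosen. Given an itinerary and a number $R\geq2$, put
$$f_j=f_{i_j,i_{j+1}},\qquad B_j=\{(x,y)\in\C^2;\ |x-x_j^0|<R\la,\ |y-\om|<R\om\la\}.$$
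For $\om$ small, depending on $R$, each $f_j$ is holomorphic and injective on $B_j$. For crossing steps this follows from Lemmas \ref{real} and \ref{extension}. For regular steps, $B_j$ is convex and $Df_j$ is close to a constant invertible matrix.

A \textbf{complex orbit} is a sequence $z_j=(x_j,y_j)\in B_j$, $j\in\Z$, with $z_{j+1}=f_j(z_j)$. It is determined by any one of its points. We proceed in four steps.

\medskip
\textbf{Step 1:} \emph{There is a constant $C_*$, independent of $R$, such that every complex orbit satisfies}
\begin{equation}\label{apriori}
|x_j-x_j^0|\leq C_*\la,\qquad |y_j-\om|\leq C_*\om\la\qquad(j\in\Z).
\end{equation}

Put $e_j=x_j-x_j^0$ and $S=\sup_j|e_j|/\la\leq R$. Call $j$ a critical time if $f_{j-1}$ crosses a junction of order $k$. Critical times are unbounded in both directions. By Lemma \ref{real}, consecutive ones $j_0<j_1$ satisfy $c/\om\leq j_1-j_0\leq C/\om$.

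Between them there are $O(1/\om)$ regular steps and at most $m$ crossings of order greater than $k$. By \eqref{regular} and Lemma \ref{extension}(i),
\begin{equation}\label{ystretch}
y_j=y_{j_0}+O(\om\la)\qquad(j_0\leq j<j_1).
\end{equation}
Summing the increments of $x$, we get $x_j-x_{j_0}=(j-j_0)y_{j_0}+O(\la)$ for $j_0\leq j\leq j_1$. For the reference orbit, $x^0_j-x^0_{j_0}=(j-j_0)\om+O(\om)$. Therefore
\begin{equation}\label{linear}
e_j-e_{j_0}=(j-j_0)(y_{j_0}-\om)+O(\la)\qquad(j_0\leq j\leq j_1).
\end{equation}
Taking $j=j_1$ and using \eqref{ystretch}, we obtain
\begin{equation}\label{ybound}
|y_j-\om|\leq C\om\la(1+S)\qquad(j\in\Z).
\end{equation}

Now let $j$ be a critical time, let $\ell$ be the junction just crossed, and put $u=|x_j-\ell|/\la$. Lemma \ref{extension}(ii) and \eqref{ybound} give
$$cu^k\leq C(1+u)^{k-1}+C(1+S),$$
so $u\leq C(1+S)^{1/k}$. Since $|x_j^0-\ell|\leq2\om$, we have $|e_j|\leq C\la(1+S)^{1/k}$ at all critical times. By \eqref{linear}, every other $e_j$ differs by $O(\la)$ from a convex combination of two such values. Hence $S\leq C(1+S)^{1/k}$, which bounds $S$ independently of $R$. Together with \eqref{ybound}, this proves \eqref{apriori}.

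From now on we fix $R\geq\max\{2,2C_*\}$, also larger than twice the constant in Lemma \ref{real}. We then take $\om_0$ small enough for this $R$. Every complex orbit lies in the compact sets
$$B_j'=\{|x-x_j^0|\leq R\la/2,\ |y-\om|\leq R\om\la/2\}\subset B_j.$$

\medskip
\textbf{Step 2:} \emph{The curve $\Gamma$ contains only finitely many periodic points.}

Suppose that the reference orbit is periodic, $z^0_{j+q}=\tau z^0_j$, and that its itinerary is periodic, $i_{j+q}=i_j+pm$. The complex orbits with $z_{j+q}=\tau z_j$ form an analytic subset of $B_0\times\dots\times B_{q-1}$. This subset is closed and lies in $B'_0\times\dots\times B'_{q-1}$. A compact analytic subset of $\C^{2q}$ is finite, so there are finitely many such orbits.

If $\Gamma$ had infinitely many periodic points, they would accumulate at a periodic point $z_0^0$. Infinitely many of those converging to $z^0_0$ would share a periodic itinerary, which is then an itinerary for $z^0$, since the arcs are closed. Their orbits would eventually be distinct periodic complex orbits for this reference orbit, a contradiction.

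\medskip
\textbf{Step 3:} \emph{A family of connecting orbits, and its stable and unstable manifolds.}

Since $\om$ is rational, $\Gamma$ has periodic points. Consider a component of their complement in $\Gamma$, parametrized by $t$, and the orbits $z_j(t)$ starting in it. There are periodic orbits $z^\pm$ such that $z_j(t)-z_j^\pm\to0$ as $j\to\pm\infty$, locally uniformly in $t$. The difference $x_j(t)-x_j^+$ has a constant sign, and its modulus decreases strictly when $j$ is replaced by $j+q$. The analogous statement holds for $z^-$.

For $t$ in a compact interval, $x_j(t)$ is therefore not a junction when $|j|$ is large. For each remaining $j$, it is a junction for only finitely many $t$. So there is a nondegenerate compact interval $J$ on which the itinerary is constant. This itinerary is periodic for $j\geq N$ and for $j\leq-N$, with $N$ large. Take the reference orbit in the interior of this family, and shrink $J$ so that all $z(t)$, $t\in J$, are complex orbits. Increase $N$ so that $z_j^\pm\in B_j'$ for $\pm j\geq N$.

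Consider the return map
$$G=\tau^{-1}\circ f_{N+q-1}\circ\dots\circ f_N$$
near its fixed point $z_N^+$. This fixed point is isolated, by the first paragraph of Step 2. At real points near the orbit $z^+$, each $f_j$ is a billiard step between two analytic curves. Hence $G$ is real-analytic and preserves an analytic area form. Moreover, the matrices $A_j=Df_j(z_j^+)$ have positive determinant and positive upper right entry $b_j$. We extend $A_j$ periodically from $j\geq N$ to $j\in\Z$.

We check the other hypotheses of Lemma \ref{stable} by the usual Jacobi field argument (compare \cite{MP}). Along a subsequence $n\to\infty$, the vectors
$$\frac{z^0_{j+nq}-z^+_{j+nq}}{|z^0_{N+nq}-z^+_{N+nq}|}$$
converge, for every $j\in\Z$, to nonzero vectors $\zeta_j$ with $\zeta_{j+1}=A_j\zeta_j$. After a common change of sign, their first components $\xi_j$ are nonnegative. If $\xi_j=0$, then $\xi_{j-1}$ and $\xi_{j+1}$ would be nonzero and of opposite signs. So $\xi_j>0$ for all $j$.

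With $\mathbf e=(0,1)$, we have
$$A_j\mathbf e=\frac{b_j}{\xi_{j+1}}\,\zeta_{j+1}+\frac{\xi_j\det A_j}{\xi_{j+1}}\,\mathbf e,$$
and both coefficients are positive. By induction, $DG(z_N^+)\mathbf e$ has positive first component. Next, the Cayley--Hamilton theorem gives
$$\xi_{N+(n+1)q}+\xi_{N+(n-1)q}=\tr DG(z^+_N)\;\xi_{N+nq}\qquad(n\in\Z).$$
A positive sequence on $\Z$ cannot be strictly concave, so the trace is at least $2$. Finally, after a translation and possibly a change of sign of $x$, the orbits $\tau^{-n}z_{N+nq}(t)$ are descending.

Let $V$ be the disc given by Lemma \ref{stable}. A \textbf{forward tail} is a sequence $(z_j)_{j\geq N+nq}$, for some $n\geq0$, with $z_{j+1}=f_j(z_j)$ and $\tau^{-n}z_{N+nq}\in V$. We take $V$ so small that all forward tails satisfy $z_j\in B_j$. Identify two tails if they agree for large $j$, and let $W^s$ be the set of classes.

The tails of index $n$ form a copy $V_n$ of $V$, and the inclusion $V_n\subset V_{n+1}$ is given by the injective holomorphic map $G$. So $W^s=\bigcup_n V_n$ is a noncompact simply connected Riemann surface. It is therefore a disc or a plane.

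The tails of $(z^0_j)$ and $(\tau^{-1}z^0_{j+q})$ are distinct points of $W^s$. In $V_n$ they are represented by consecutive points of a descending orbit, so their Poincar\'e distance in $V_n$ tends to zero. If $W^s$ were a disc, the Schwarz lemma would make their distance in $W^s$ zero. Hence $W^s\cong\C$.

The same construction, with the inverse return map at $z^-_{-N}$, gives a Riemann surface $W^u\cong\C$ of backward tails.

\medskip
\textbf{Step 4:} \emph{The family of Step 3 cannot exist.}

Let $\mathcal U\subset W^u\times W^s\cong\C^2$ be the set of pairs $(\alpha,\beta)$ that are the backward and forward tails of one complex orbit. That orbit is determined by $\alpha$ alone, and also by $\beta$ alone. So both projections of $\mathcal U$ are injective. The map $z_0:\mathcal U\to B_0$ is injective and bounded.

We claim that $\mathcal U$ is a closed analytic subset of $\C^2$. Near any given point of $\C^2$ there is a time $M$ such that the points $z_{-M}(\alpha)$ and $z_M(\beta)$ of the tails are defined and holomorphic. Let $O$ be the open set of those $\alpha$ for which the successive images of $z_{-M}(\alpha)$ lie in $B_j$ for $-M\leq j\leq M$. Then $(\alpha,\beta)\in\mathcal U$ if and only if
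\begin{equation}\label{match}
\alpha\in O\quad\text{and}\quad f_{M-1}\circ\dots\circ f_{-M}\big(z_{-M}(\alpha)\big)=z_M(\beta).
\end{equation}
By Step 1, the intermediate points then lie in the compact sets $B_j'\subset B_j$. So both conditions in \eqref{match} pass to limits of points of $\mathcal U$. This proves the claim.

The orbits $z(t)$, $t\in J$, give uncountably many points of $\mathcal U$. Since its projections are injective, $\mathcal U$ has an irreducible component $\mathcal C$ of dimension one. On the normalization of $\mathcal C$, the function $\alpha$ is holomorphic and injective off a discrete set. Being open, it is injective. Thus
$$\mathcal C=\{(\alpha,h(\alpha));\ \alpha\in U\},$$
where $U\subset\C$ is a domain and $h$ is holomorphic. Because $\mathcal C$ is closed, $|h(\alpha)|\to\infty$ as $\alpha$ tends to any point of $\partial U$.

Let $\alpha_*\in\partial U$, and choose a disc around $\alpha_*$ in which $|h|>1$ on $U$. The function equal to $1/h$ on $U$ and to $0$ off $U$ is continuous in this disc, and holomorphic wherever it is nonzero. By Rad\'o's theorem \cite[Chapter 12]{Ru}, it is holomorphic. It is not identically zero, so $\alpha_*$ is isolated in $\C\setminus U$. Hence $\overline U$ is open, so $\overline U=\C$ and $\C\setminus U$ is discrete.

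The map $z_0$ is holomorphic and bounded on $U$. It extends to a bounded entire map, which is constant by Liouville's theorem. This contradicts its injectivity, and Theorem \ref{thmA} is proved. \qed

\section{Two Models}\label{models}

\subsection{The Hexagonal String Table}

Let $A_i$, $i\in\Z/6\Z$, be the vertices of a regular hexagon of side $2$. Let $P_i$ be the apex of the equilateral triangle built outward on $A_iA_{i+1}$. The table of \cite{Fe} is bounded by six arcs. The arc from $P_{i-1}$ to $P_i$ lies on the ellipse with foci $A_{i-1},A_{i+1}$ and semi-axes $3$ and $\sqrt6$.

The two arcs meeting at $P_i$ have the same focal lines there, so they have the same normal. They are mirror images in this normal. The curvature of each arc is $3\sqrt6\,(r_1r_2)^{-3/2}$, where $r_1,r_2$ are the distances to its foci. At $P_i$ these distances are $2$ and $4$ for both arcs, so the boundary is $C^2$.

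Since $P_i$ lies on neither axis of the ellipses, the one-sided derivatives of the curvature at $P_i$ are nonzero. By symmetry they are opposite. Thus each $P_i$ is a junction of order $3$, and by Theorem \ref{thmB} this billiard has positive entropy.

\subsection{Tables of High Smoothness Near the Disc}

For an integer $n\geq1$ and small $\e\neq0$, consider the table with support function
$$H(\theta)=1+\e|\sin\theta|^{2n+1}.$$
Its radius of curvature is
$$H+H''=1+\e\left(2n(2n+1)|\sin\theta|^{2n-1}-4n(n+1)|\sin\theta|^{2n+1}\right)>0.$$
The boundary is of class $C^{2n}$ and has two junctions, both of order $2n+1$. So the entropy is positive for all $n$ and all small $\e\neq0$.

For large $n$, Lazutkin's caustics accumulate on the boundary \cite{L}. Hence Theorem \ref{thmA} cannot be extended to irrational rotation numbers.

\section{Further Directions}\label{further}

Theorem \ref{thmB} reduces the entropy question for piecewise analytic tables to analytic ones, where it remains open. Steps 2 to 4 use little about the table beyond the bound \eqref{apriori}. It is natural to ask which complex singularities of an analytic boundary can play the role of a junction in that bound.

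The proof uses the analytic continuation of each arc past its ends, so it does not apply to piecewise $C^\infty$ tables. It also gives no lower bound for the entropy or for the splitting of the separatrices. Such a bound, in terms of $\om$ and of the order of the junctions, would be of interest.

\appendix

\section{Proof of Lemma \ref{extension}}\label{appA}

Here $o(1)$ is uniform on $D$ as $\om\to0$ with $R$ fixed, while the constants in $O(\cdot)$ do not depend on $R$.

Use the graphs $Y=F_\pm(X)$ at the junction. Put $\kappa_0=F_\pm''(0)>0$, $\theta_\pm=\arctan F_\pm'$ and
$$\Delta=F_+-F_-=\gamma X^r(1+O(X)),\qquad\gamma\neq0.$$
On the two arcs, the Lazutkin coordinates have the form $x-\ell=\chi_\pm(X)$ and $y=\psi_\pm(X)\p$. The functions $\chi_\pm,\psi_\pm$ are analytic, with $\chi_\pm(0)=0$, $\chi_+'(0)=\chi_-'(0)>0$ and $\psi_\pm(0)=\psi_0>0$. The two curvatures differ by $O(X^{r-2})$, so
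$$\psi_+-\psi_-=O(X^{r-2}),\qquad\chi_+-\chi_-=O(X^{r-1}),\qquad\theta_+-\theta_-=O(X^{r-1}).$$
A point of $D$ corresponds to a state $(X,\p)$ on the first arc, with $X=O(R\la)$ and $\p=(\om/\psi_0)(1+o(1))$.

The outgoing complex line meets the graph of $F_-$ at the zeros of
$$P(Z)=F_-(Z)-F_-(X)-(Z-X)\tan(\theta_-(X)+\p).$$
In a fixed small disc, $P$ has exactly two zeros, $X$ and $X^*=X+d$, where $d=(2\p/\kappa_0)(1+o(1))$. We have $P(Z)=(Z-X)(Z-X^*)Q(Z)$, with $Q(Z)=\kappa_0/2+o(1)$ for $Z=O(R\la)$. Put $\p^*=\theta_-(X^*)-\theta_-(X)-\p$. Then $(X^*,\p^*)$ is the regular step of the first arc, so its Lazutkin coordinates $(x^*,y^*)$ satisfy \eqref{regular}.

The same line meets the graph of $F_+$ at the zeros of $P+\Delta$. On the circle $|Z-X^*|=|d|/2$ we have $|P|\geq c\om^2$. On the disc it bounds, $\Delta=o(\om^2)$, because $\la^r\leq\la^k=\om^2\la$. By Rouch\'e's theorem, $P+\Delta$ has a unique zero $X'$ in this disc, and $X'$ is holomorphic in $(X,\p)$. Define
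$$\p'=\theta_+(X')-\theta_-(X)-\p.$$
For a real state that crosses the junction, the next vertex is $X+d(1+o(1))$, so it equals $X'$. Thus $(X,\p)\mapsto(X',\p')$ extends the crossing step.

This map is injective. Indeed, $(X',\p')$ determines the line, and hence the pair $\{X,X^*\}$. Of these two points, $X$ is the one with smaller real part.

The equation $P(X')=-\Delta(X')$ shows first that $X'-X^*=o(\om)$, and then that
$$X'-X^*=-\frac{2\Delta(X')}{\kappa_0d}\,(1+o(1)).$$
Consequently $x'-x^*=O(|X'-X^*|+|X'|^{r-1})=o(\om)$, which gives $|x'-x-y|\leq\om$. Also,
$$\p'-\p^*=\kappa_0(X'-X^*)(1+o(1))+O(|X'|^{r-1}).$$
Since $y'-y^*=\psi_+(X')\p'-\psi_-(X^*)\p^*$ and $y^*-y=O(\om^3)$, we obtain
\begin{equation}\label{kick}
y'-y=A\,\frac{(x'-\ell)^r}{\om}\,(1+o(1))+O\!\left(|x'-\ell|^{r-1}+\om|x'-\ell|^{r-2}+\om^3\right),
\end{equation}
with a constant $A\neq0$ that depends only on the junction.

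If $r>k$, every term in \eqref{kick} is $o(\om\la)$, which proves (i). If $r=k$, the first term has modulus $|A|u^k\om\la(1+o(1))$. The remainder is at most $C(1+u)^{k-1}\om\la$, since $\la^{k-1}=\om^2\leq\om\la$ and $\la^{k-2}\leq\la$. This proves (ii). \qed

\section{Proof of Lemma \ref{stable}}\label{appB}

If the trace exceeds $2$, then $0$ is a saddle and we take a local stable disc as $V$. Assume that the trace equals $2$. In this appendix, constants depend on $G$.

\medskip
\emph{Normal form.} Since $\partial x'/\partial y\neq0$, we may use the coordinates $(x,v)$, where $v=x'-x$. Then
$$G(x,v)=(x+v,\ v+g(x,v)),$$
and $g$ vanishes to second order, because $DG(0)$ has trace $2$ and determinant $1$. The fixed point is isolated, so $g(x,0)=ax^\nu+O(x^{\nu+1})$ with $a\neq0$ and $\nu\geq2$.

If $\varrho\,dx\wedge dv$ is the invariant area form, then $1+g_v-g_x=\det DG=\varrho/(\varrho\circ G)$. On $v=0$ the right side is $1+O(x^\nu)$. Hence $g_v(x,0)=O(x^{\nu-1})$, and
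\begin{equation}\label{g}
g(x,v)=ax^\nu+O\!\left(|x|^{\nu+1}+|x|^{\nu-1}|v|+|v|^2\right).
\end{equation}
Put $\mu=(\nu+1)/2\geq3/2$.

\medskip
\emph{Descending orbits.} Along such an orbit, $v_n<0$ and $\sum_{j\geq n}|v_j|=x_n$. Writing $g_j=g(x_j,v_j)$ and summing $v_j^2-v_{j+1}^2$, we get
\begin{equation}\label{energy}
v_n^2=\sum_{j\geq n}g_j\,(|v_j|+|v_{j+1}|).
\end{equation}
By \eqref{g}, $|g_j|\leq C(x_j^\nu+v_j^2)$. So $M_n=\sup_{j\geq n}|v_j|$ satisfies $M_n^2\leq Cx_n(x_n^\nu+M_n^2)$, and $v_n=O(x_n^\mu)$. It follows that $x_{n+1}/x_n\to1$ and $g_n=ax_n^\nu(1+o(1))$. Now \eqref{energy} is a Riemann sum, and it gives $v_n^2=(a/\mu)x_n^{2\mu}(1+o(1))$. Therefore $a>0$, and
$$v_n=-b\,x_n^\mu(1+o(1)),\qquad b=\sqrt{a/\mu}.$$

\medskip
\emph{An invariant graph.} Introduce the coordinates $(t,w)$ by
$$t=\frac{x^{1-\mu}}{b(\mu-1)},\qquad v=-b\,x^\mu(1+w).$$
We take $t$ in the sector $\Sigma=\{|\arg(t-t_0)|<\pi/4\}$, with $t_0>0$ large. The map $t\mapsto x$ is injective on $\Sigma$. By \eqref{g}, the map $G$ becomes
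\begin{equation}\label{tw}
t'=t+1+w+O(1/t),\qquad w'=w+\frac{\sigma}{t}\left(2w+w^2+o(1)\right),\qquad\sigma=\frac{\mu}{\mu-1}>1,
\end{equation}
uniformly for $|w|\leq1$ as $t\to\infty$ in $\Sigma$.

Fix $\e=1/10$. For $t_0$ large, \eqref{tw} shows that $t'\in\Sigma$ whenever $t\in\Sigma$ and $|w|\leq\e$. It also shows that $\operatorname{Re}(w'/w)>1$ on $|w|=\e$. Thus $w'$ has modulus greater than $\e$ on that circle and winds once around $0$.

Let $\mathcal H$ be the set of holomorphic functions $\eta$ on $\Sigma$ with $|\eta|\leq\e$. It is convex and compact for locally uniform convergence. For $\eta\in\mathcal H$ and $t\in\Sigma$, Rouch\'e's theorem gives a unique solution $w=\widehat\eta(t)$ of
$$w'(t,w)=\eta(t'(t,w)),\qquad|w|<\e.$$
The integral formula for this root shows that $\widehat\eta\in\mathcal H$ and that $\eta\mapsto\widehat\eta$ is continuous. By the Schauder--Tychonoff theorem there is a fixed point $\eta$. Its graph $V$ is an embedded disc with $G(V)\subset V$, and it is arbitrarily close to $0$ if $t_0$ is large. This proves (i).

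\medskip
\emph{Descending orbits enter $V$.} Along a descending orbit, $t_n$ is real, $w_n\to0$ and $t_{n+1}-t_n\to1$. Put $E_n=w_n-\eta(t_n)$ and
$$\Phi_n(w)=w'(t_n,w)-\eta(t'(t_n,w)).$$
Then $\Phi_n(w_n)=E_{n+1}$ and $\Phi_n(\eta(t_n))=0$.

Let $n$ be large and $|w|\leq\e$. The point $t'(t_n,w)$ is at distance at least $t_n/2$ from $\partial\Sigma$, so $|d\eta/dt|\leq2\e/t_n$ there. Differentiating \eqref{tw} in $w$ by Cauchy's estimates, we find
$$\operatorname{Re}\frac{d\Phi_n}{dw}\geq1+\frac{2\sigma(1-\e)-2\e-o(1)}{t_n}\geq1+\frac1{t_n}.$$
Hence $|E_{n+1}|\geq(1+1/t_n)|E_n|$. The sequence $E_n$ is bounded and $\sum1/t_n$ diverges, so $E_n=0$ for all large $n$.

Finally, $V\cong\Sigma$, and the Poincar\'e distance in $\Sigma$ between $t_n$ and $t_{n+1}$ is $O(1/t_n)$. This proves (ii). \qed

\begin{thebibliography}{99}

\bibitem{A} S.~B. Angenent. A remark on the topological entropy and invariant circles of an area preserving twistmap. In \emph{Twist Mappings and Their Applications}, IMA Vol. Math. Appl. 44, Springer, 1992.

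\bibitem{ADK} A.~Avila, J.~De~Simoi and V.~Kaloshin. An integrable deformation of an ellipse of small eccentricity is an ellipse. \emph{Ann. of Math.} 184, 2016.

\bibitem{BFLS} I.~Baldom\'a, A.~Florio, M.~Leguil and T.~M.-Seara. Chaoticity of generic analytic convex billiards. arXiv:2605.19897, 2026.

\bibitem{BM} M.~Bialy and A.~E. Mironov. The Birkhoff--Poritsky conjecture for centrally-symmetric billiard tables. \emph{Ann. of Math.} 196, 2022.

\bibitem{BY} M.~Bialy and B.~Youssin. Numerical non-integrability of hexagonal string billiard. Preprint, 2022.

\bibitem{BS} L.~Bunimovich and R.~Shapiro. A challenger to elliptic billiards fails: String construction over convex polygons and the Birkhoff--Poritsky conjecture. arXiv:2305.03095, 2023.

\bibitem{Ch} J.~Cheng. Variational approach to homoclinic orbits in twist maps and an application to billiard systems. \emph{Z. Angew. Math. Phys.} 55, 2004.

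\bibitem{CR} A.~Clarke and R.~Ram\'irez-Ros. Chaotic properties of billiards in circular polygons. \emph{Comm. Math. Phys.}, 2024. arXiv:2309.09892.

\bibitem{DR} A.~Delshams and R.~Ram\'irez-Ros. Poincar\'e--Melnikov--Arnold method for analytic planar maps. \emph{Nonlinearity} 9, 1996.

\bibitem{Du} R.~Dujardin. H\'enon-like mappings in $\C^2$. \emph{Amer. J. Math.} 126, 2004.

\bibitem{Fe} H.~L. Fetter. Numerical exploration of a hexagonal string billiard. \emph{Physica D} 241, 2012.

\bibitem{Fo} E.~Fontich. Stable curves asymptotic to a degenerate fixed point. \emph{Nonlinear Anal.} 35, 1999.

\bibitem{G} A.~Glutsyuk. On polynomially integrable Birkhoff billiards on surfaces of constant curvature. \emph{J. Eur. Math. Soc.} 23, 2021.

\bibitem{H} A.~Hubacher. Instability of the boundary in the billiard ball problem. \emph{Comm. Math. Phys.} 108, 1987.

\bibitem{KS} V.~Kaloshin and A.~Sorrentino. On the local Birkhoff conjecture for convex billiards. \emph{Ann. of Math.} 188, 2018.

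\bibitem{L} V.~F. Lazutkin. The existence of caustics for a billiard problem in a convex domain. \emph{Math. USSR Izv.} 7, 1973.

\bibitem{MP} R.~S. MacKay and I.~C. Percival. Converse KAM: theory and practice. \emph{Comm. Math. Phys.} 98, 1985.

\bibitem{M} J.~N. Mather. Glancing billiards. \emph{Ergodic Theory Dynam. Systems} 2, 1982.

\bibitem{O1} OpenAI. Rigidity of smooth billiards with a continuous caustic collar. Preprint, github.com/openai/math, 2026.

\bibitem{O2} OpenAI. Continuous phase foliations create analytic caustic collars. Preprint, github.com/openai/math, 2026.

\bibitem{Ru} W.~Rudin. \emph{Real and Complex Analysis}, 3rd edition. McGraw-Hill, 1987.

\bibitem{U} S.~Ushiki. Sur les liaisons-cols des syst\`emes dynamiques analytiques. \emph{C. R. Acad. Sci. Paris} 291, 1980.

\bibitem{XZ} Z.~Xia and P.~Zhang. Homoclinic points for convex billiards. \emph{Nonlinearity} 27, 2014.

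\end{thebibliography}

\end{document}
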